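# Class numbers of totally real cubic orders and the number of periodic tori of bounded volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of the class numbers of all totally real cubic orders with regulator at most $x$ is asymptotic to $Ce^{3\sqrt x}/x$, with an explicit constant $C$. This gives the asymptotic number of periodic tori of volume at most $x$ in the space of Weyl chambers of $\mathrm{SL}_3(\mathbb Z)$. In this ordering almost all periodic tori are nearly hexagonal, and a positive proportion come from cyclic fields.

## 1. Introduction

### 1.1. Previous work

Sarnak [Sa] separated the class number from the regulator by ordering real quadratic orders by regulator. In the normalization of [DH], his theorem reads $\sum_{R(O)\le x}h(O)\sim e^{2x}/2x$. Deitmar [De1] proved an analogue for complex cubic orders under local conditions. Deitmar and Hoffmann [DH] removed those conditions and obtained $e^{3x}/3x$. Deitmar and Pavey [DP] treated totally complex quartic orders under local conditions.

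All these orders have unit rank one. As the introduction of [DH] explains, the trace formula counts units rather than orders, and in higher unit rank it does not even suggest a conjecture. The known prime geodesic theorems in higher rank [De2, DGS, DL] accordingly count pairs (order, unit), ordered by the size of the unit and weighted by the product $hR$.

For totally real cubic orders, ordering by regulator means ordering periodic tori by volume. There are finitely many tori of bounded volume [Oh], and they equidistribute [ELMV]. The proof of Cusick's regulator inequality [Cu] bounds their number by $e^{(4+o(1))\sqrt x}$, and Shanks's simplest cubic fields [Sh] give the lower bound $e^{(3-o(1))\sqrt x}$. To my knowledge even the exponent was unknown. We determine the asymptotics.

### 1.2. Results

Let $O$ be an order in a totally real cubic field $K$, with discriminant $D_O$ and regulator $R(O)$. Put $h(O)=|\mathrm{Pic}\,O|$. Let $h^*(O)$ be the number of $K^\times$-classes of lattices in $K$ whose ring of multipliers is $O$. The symbol $\mathbf h$ denotes either $h$ or $h^*$.

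Let $\mathcal C$ be the set of triples $c=(c_1,c_2,c_3)$ of nonzero, pairwise coprime integers with
$$c_1c_2c_3\mid c_1^3+c_2^3+c_3^3 .$$
Put
$$\Pi=\Pi(c)=|c_1c_2c_3|,\qquad Q=Q(c)=\tfrac12\sum_{i<j}\log^2|c_i/c_j| .$$
In (6.1) we define Euler products $\mathfrak S(c)$, depending on the choice of $\mathbf h$, with $0<\mathfrak S(c)\ll_\varepsilon\Pi^\varepsilon$.

**Theorem 1.** *Let $O$ run over the isomorphism classes of totally real cubic orders. Then*
$$\sum_{R(O)\le x}\frac{\mathbf h(O)}{|\mathrm{Aut}\,O|}=C\,\frac{e^{3\sqrt x}}{x}\Big(1+O(x^{-1/2})\Big),\qquad C=\frac1{72}\sum_{c\in\mathcal C}\frac{\mathfrak S(c)}{\Pi^2}.\tag{1.1}$$
*More precisely, for an absolute constant $\delta>0$ the sum equals*
$$\frac1{24}\sum_{\substack{c\in\mathcal C\\ \Pi\le e^{\sqrt x/100}}}\frac{\mathfrak S(c)}{\Pi^2}\int_{\sqrt x/2}^{\sqrt{x+Q}}\frac{e^{3t}\,dt}{t^2-Q}+O\big(e^{(3-\delta)\sqrt x}\big).\tag{1.2}$$
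*Formula (1.1) also holds without the weights $1/|\mathrm{Aut}\,O|$, with a larger constant given in §7.*

Let $\mathsf M$ be the group of diagonal sign matrices in $\mathrm{SL}_3(\mathbb R)$. A *periodic torus* is a compact orbit of the positive diagonal group on the space of Weyl chambers $\mathsf M\backslash\mathrm{SL}_3(\mathbb R)/\mathrm{SL}_3(\mathbb Z)$. Its periods form a lattice in $\{t\in\mathbb R^3:\sum t_i=0\}$. Its *volume* is the covolume of that lattice for $dt_1dt_2$. Its *shape* is the lattice up to scaling.

**Theorem 2.** *The number of periodic tori of volume at most $x$ is asymptotic to $6C^*e^{3\sqrt x}/x$, where $C^*$ is the constant in (1.1) for $\mathbf h=h^*$. A positive proportion of these tori come from cyclic cubic fields. As $x\to\infty$, the distribution of their shapes converges to the point mass at the hexagonal lattice $\{n\in\mathbb Z^3:\sum n_i=0\}$.*

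The shapes of periodic tori are dense [DGL]. Corso and Rodriguez Hertz [CR] record an expectation of Margulis that, in the volume ordering, most of their mass escapes to infinity. Theorem 2 shows that this fails in the space of Weyl chambers. We make no claim about the variant without $\mathsf M$, in which the periods come from totally positive units.

For maximal orders we use the following statement.

> **(SF)** If $E\in\mathbb Z[X]$ is irreducible of degree at most $4$ and has no fixed prime-square divisor, then the integers $j$ with $E(j)$ squarefree have density $\prod_p\big(1-p^{-2}\#\{j\bmod p^2:p^2\mid E(j)\}\big)$.

This is elementary in degree at most 2 and is due to Hooley [Ho] in degree 3. Degree 4 is the main result of the recent preprint [OAI].

**Theorem 3.** *Let $K$ run over the isomorphism classes of totally real cubic fields. Then $\sum_{R_K\le x}h_K\asymp e^{3\sqrt x}/x$. Granting (SF) in degree $4$, the sum is asymptotic to $C'e^{3\sqrt x}/x$ for some $C'>0$.*

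Only the last assertion depends on [OAI].

### 1.3. Method

We show that almost all of the sum comes from orders containing three units that satisfy
$$c_1w_1+c_2w_2+c_3w_3=0$$
with small integers $c_i$. For fixed $c$ these orders lie in a one-parameter family. Special cases appear in [Sh, Th, En], and closely related families in [DS].

The main work is to discard all other orders (Proposition 8). If the discriminant is small, a shortest unit typically generates a subring of large index, and such units are rare (§3). If the discriminant is large, a suitable basis $u,v$ of the units satisfies a linear relation among $1,u,v,uv$ with small coefficients. Unless one coefficient vanishes, this relation nearly determines the field. Finally we average the class number formula over each family (§6).

Throughout, $x$ is large and
$$N=e^{\sqrt x}.$$
Implied constants may depend on $\varepsilon$. We use the divisor bound and dyadic decompositions freely. All cubic fields are totally real.

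## 2. Cubic orders

Let $u\ne1$ be a unit of norm one, with conjugates $|u_1|\ge|u_2|\ge|u_3|$ and minimal polynomial
$$f=X^3-aX^2+bX-1 .$$
Put $H(u)=|u_1/u_3|$. Then
$$\sqrt{\operatorname{disc}f}=H(u)\prod_{i<j}|1-u_j/u_i|\le 8H(u).\tag{2.1}$$
The *type* of $u$ is the pair $(A,B)$ of the least powers of $2$ exceeding $|u_1|$ and $|u_3|^{-1}$. We have
$$|a|\le3A,\qquad |b|\le3B,\qquad AB\asymp H(u),\qquad A,B\gg(AB)^{1/3}.$$

There are $O(AB)$ polynomials of each type. In particular the logarithmic unit lattices of cubic fields are uniformly discrete. Hence $R(O)\gg1$, and for $Y\ge1$ a cubic field has $O(Y^2)$ units with $\log H(u)\le Y$.

Define $L(s,O)=\prod_pL_p(s,O)$, where
$$L_p(s,O)=(1-p^{-s})\prod_{\mathfrak m\ni p}(1-|O/\mathfrak m|^{-s})^{-1}$$
and $\mathfrak m$ runs over maximal ideals. Each $L_p$ is a product of at most two factors $(1-\zeta p^{-s})^{-1}$ with $|\zeta|=1$. The function $L(s,O_K)=\zeta_K(s)/\zeta(s)$ is entire. The class number formula and [Ne, Theorem I.12.12] give
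$$h(O)R(O)=\tfrac14\sqrt{D_O}\,L(1,O),\qquad L(1,O)\ll D_O^\varepsilon.\tag{2.2}$$

The next two lemmas belong to the classical theory of cubic rings; compare [DF]. Put $\chi_p^*(O)=2$ if $O/pO\cong\mathbb F_p[X,Y]/(X,Y)^2$, and $\chi_p^*(O)=1$ otherwise.

**Lemma 1.** *We have $h^*(O)=h(O)\prod_p\chi_p^*(O)$ and*
$$\sum_{O'\supseteq O}h^*(O')\ll D_O^{1/2+\varepsilon}.\tag{2.3}$$

*Proof.* Each genus of lattices with multiplier ring $O$ contains $h(O)$ classes, so we count local classes. If $\Lambda$ has multiplier ring $O_p=O\otimes\mathbb Z_p$, then $V=\Lambda/p\Lambda$ is a faithful three-dimensional $O/pO$-module.

If $\chi_p^*(O)=1$, then $O/pO$ is a product of quotients of $\mathbb F_p[X]$. So $V$ is cyclic, and $\Lambda\cong O_p$ by Nakayama's lemma.

Otherwise let $\mathfrak m$ be the maximal ideal of $O/pO$. If $\dim\mathfrak mV=2$, then $V$ is cyclic. If $\dim\mathfrak mV=1$, faithfulness forces the socle of $V$ to be one-dimensional, so the dual of $V$ is cyclic. Thus $\Lambda$ is isomorphic to $O_p$ or to its dual. These two are not isomorphic, since $O/pO$ has a two-dimensional socle.

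For (2.3), an overorder $O'$ of index $m$ is determined by the overlattice $O'/\mathbb Z$ of the rank-two lattice $O/\mathbb Z$. There are $O(m^{1+\varepsilon})$ of these. Also $m^2\mid D_O$ and $\sqrt{D_{O'}}=\sqrt{D_O}/m$. Now use (2.2). ∎

**Lemma 2.** *Let $\theta$ have characteristic polynomial $f$, and let $O$ be a cubic order containing $\mathbb Z[\theta]$ with finite index. There are positive integers $g\mid n$ and a class $s\bmod n$, which together determine $O$, such that*
$$[O:\mathbb Z[\theta]]=g^2n,\qquad f\equiv(X-s)^3\pmod g,\qquad f(s+nX)\in gn^2\mathbb Z[X].\tag{2.4}$$
*The same holds over $\mathbb Z_p$, and $\mathbb Z_p[\theta]$ has at most $2p^{2j/3}$ overorders of index $p^j$.*

*Proof.* Write $\theta=s+g\omega$ with $\omega$ primitive in $O/\mathbb Z$, and extend $1,\omega$ to a basis $1,\omega,\xi$. After translating $\omega$ and $\xi$ by integers and adjusting the sign of $\xi$, we have
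$$\omega\xi=e\in\mathbb Z,\qquad \omega^2=a_0+a_1\omega+m\xi,\qquad m>0.$$
Multiplying the second equation by $\xi$ shows that $m\mid e$ and $m\mid a_0$. Multiplying it by $\omega$ shows that $\omega$ has characteristic polynomial $f_\omega=X^3-a_1X^2-a_0X-me$. Since $f(s+gX)=g^3f_\omega(X)$, we obtain (2.4) with $n=gm$.

The order $O$ is spanned by $1$, $\omega$ and $\omega(\omega-\operatorname{Tr}\omega)/m$. This span does not change when $\omega$ is shifted by a multiple of $m$. So $g$, $n$ and $s\bmod n$ determine $O$.

Any other admissible $s'$ for the same $g,m$ has the form $s+gt$, because $(\theta-s')/g$ is integral. Then $f_\omega(t)\equiv f_\omega'(t)\equiv0\pmod m$, and therefore
$$t^3\equiv tf_\omega'(t)-2f_\omega(t)\equiv0\pmod m.$$
This leaves at most $m^{2/3}$ classes $t\bmod m$. Sum over $g^3m=p^j$. ∎

## 3. Units of large index

**Lemma 3.** *Up to isomorphism, the number of pairs $(O,u)$, where $u\ne1$ is a norm-one unit of $O$ with $H(u)\le T$ and $[O:\mathbb Z[u]]\asymp I$, is*
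$$\ll T^\varepsilon\big(T/I+\sqrt{TI}\big).$$

The use of short lattice vectors below is in the spirit of Greaves [Gr].

*Proof.* Fix the type $(A,B)$. We may take $T=AB$, and $I\ll T$ by (2.1). By Lemma 2 it suffices to count quadruples $(f,g,n,s)$ satisfying (2.4), with $f$ irreducible, $g\asymp G$, $n\asymp M$ and $G^2M\asymp I$.

Since $f(0)=-1$, we have $\gcd(s,n)=1$ and $s^3\equiv1\pmod g$. So there are $O(T^\varepsilon M^2/G)$ triples $(g,n,s)$. Call a triple *occupied* if it occurs in a quadruple.

Equip the lattice
$$\Lambda=\{(y,z)\in\mathbb Z^2:y\equiv sz\pmod n\}$$
with the norm $\max(A|y|,B|z|)$. Choose a shortest nonzero vector $(y,z)$ and let $\mu$ be its norm. Minkowski's theorem gives $\mu^2\le Tn$.

Suppose that two polynomials belong to the same triple, and that their coefficients differ by $(a',b')$. By (2.4),
$$b'\equiv sa'\pmod{gn^2},\qquad b'\equiv2sa'\pmod{gn}.$$
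Hence $(b',a')/gn$ is a vector of $\Lambda$ of norm $O(T/gn)$. The number of polynomials belonging to an occupied triple is therefore
$$\ll1+\frac{T}{gn\mu}+\frac{T}{g^2n^3}.\tag{3.1}$$
The third term, summed over all triples, gives $O(T^{1+\varepsilon}/I)$.

If $yz=0$, then the nonzero coordinate is $\pm n$. So $\mu\gg T^{1/3}M$, and hence $M\ll T^{1/3}$. For these triples the first two terms of (3.1) contribute $O(T^{2/3+\varepsilon})$. This is acceptable, because $T^{2/3}=(T/I)^{1/3}(\sqrt{TI})^{2/3}$. Assume from now on that $yz\ne0$.

*The second term.* Given $(y,z)$ and $n$, there are at most $\gcd(z,n)$ choices of $s$ and $O(T^\varepsilon)$ choices of $g$. So each vector arises from $O(T^\varepsilon M)$ triples. There are $O(r^2/T)$ integer vectors with $yz\neq0$ and norm at most $r$. Summing dyadically over $r\ll\sqrt{TM}$ gives $O(T^\varepsilon\sqrt{TM})$.

*The first term.* We count occupied triples. Write $(y,z)=d(y_0,z_0)$ with $y_0,z_0$ coprime and $d>0$. Since $\Lambda\supseteq n\mathbb Z^2$, minimality implies $d\mid n$. Write $n=dn_0$. Then $y_0\equiv sz_0\pmod{n_0}$, and (2.4) gives
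$$y_0^3-ay_0^2z_0+by_0z_0^2-z_0^3=n_0^2e$$
for an integer $e$. Irreducibility gives $e\ne0$. The left side is $O(\mu^3/Td^3)$, so $|e|\ll d^{-1}\sqrt{T/M}$.

Now fix $d,y_0,z_0,e$. We have
$$n_0^2e\equiv y_0^3-z_0^3\pmod{y_0z_0},$$
and the right side is coprime to the modulus. Thus $n_0$ lies in $O(T^\varepsilon)$ residue classes. Since $|y_0z_0|\le\mu^2/Td^2\ll M/d$, there are $O(T^\varepsilon M/d|y_0z_0|)$ choices of $n_0$. For each, there are at most $d$ choices of $s$ and $O(T^\varepsilon)$ choices of $g$. The number of occupied triples is therefore
$$\ll T^\varepsilon\sum_{1\le d,|y_0|,|z_0|\ll T}\frac{\sqrt{T/M}}{d}\cdot\frac{M}{|y_0z_0|}\ll T^{2\varepsilon}\sqrt{TM}.$$
As $M\ll I$, the lemma follows. ∎

## 4. The families

A *pair* $(K,U)$ consists of a cubic field and a subgroup $U\cong\mathbb Z^2$ of its norm-one units. Write $R(U)$ for its regulator, and put
$$O_U=\mathbb Z[U],\qquad W=W(U)=\sqrt{D_{O_U}}.$$
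An order $O$ gives the pair with $U=O^1$, its group of norm-one units. Then $O\supseteq O_U$ and $R(O)=R(U)$.

Let $c$ be a triple of nonzero, pairwise coprime integers. Let $P_c=\mathbb Z^3/\mathbb Zc$, and let $e_1,e_2,e_3$ be the images of the standard basis. This is a rank-two lattice. For a suitable orientation, $\det(e_1,e_2)=c_3$, and cyclically.

Let $\mathcal F_c$ be the set of integral cubic forms $F$ on $P_c$ with
$$F(e_1)=F(e_2)=F(e_3)=1,$$
and put $\Delta_c=\prod_i\det(e_i,\cdot)$.

**Lemma 4.** *The set $\mathcal F_c$ is nonempty if and only if $c\in\mathcal C$. In that case $\mathcal F_c=F_0+\mathbb Z\Delta_c$ for any $F_0\in\mathcal F_c$.*

*Proof.* The conditions on $F$ are linear, so solvability can be tested over each $\mathbb Z_p$. By symmetry assume $p\nmid c_1c_2$. Then $e_1,e_3$ is a basis over $\mathbb Z_p$, and
$$F(Xe_1+Ye_3)=X^3+bX^2Y+aXY^2+Y^3 .$$
The condition $F(e_2)=1$ reads $\sum c_i^3+c_1c_3(bc_1+ac_3)=0$. It is solvable exactly when $c_3\mid\sum c_i^3$ in $\mathbb Z_p$.

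Two solutions differ by a multiple of $\Delta_c$, which is primitive by Gauss's lemma. ∎

For $F\in\mathcal F_c$, extend $e_3$ to a basis $e_3,e$ and put
$$O_F=\mathbb Z[X]/\big(F(Xe_3-e)\big)=\mathbb Z[\theta].$$
Its discriminant $D_F$ is the discriminant of $F$. The embedding $P_c\to O_F$ given by $e_3\mapsto1$, $e\mapsto\theta$ identifies $F$ with the norm. So the images $w_1,w_2,w_3=1$ of $e_1,e_2,e_3$ are units of norm one.

A *marking* of $(K,U)$ consists of:

- a triple $w_1,w_2,w_3\in U$, taken up to a common factor, whose ratios generate $U$;
- a primitive vector $c\in\mathbb Z^3$ with $\sum c_iw_i=0$.

**Lemma 5.** *For a marking, normalized by $w_3=1$, we have $c\in\mathcal C$, and the norm defines a form $F\in\mathcal F_c$. The data $(c,F)$ determine the marked pair up to isomorphism. Moreover*
$$O_U=O_F,\qquad[O_U:\mathbb Z[w_1]]=|c_2|^3,\qquad[O_U:\mathbb Z[w_2]]=|c_1|^3 .$$

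*Proof.* No $c_i$ vanishes, since no ratio of two of the units is rational. A prime dividing two of the $c_i$ would divide the third, so they are pairwise coprime. The map $e_i\mapsto w_i$ identifies $P_c$ with a lattice $\mathbb Z+\mathbb Z\theta\subset O_K$. Thus $O_U=\mathbb Z[w_1,w_2]=\mathbb Z[\theta]$, and $c\in\mathcal C$ by Lemma 4. Finally, $w_1\equiv\pm c_2\theta$ and $w_2\equiv\pm c_1\theta$ modulo $\mathbb Z$. ∎

To parametrize $\mathcal F_c$, put $\Phi(X)=F(c_1e_1+Xc_3e_3)$. Its leading coefficient is $c_3^3$, and $\Phi(0)=c_1^3$, $\Phi(1)=-c_2^3$. Hence
$$\frac{\Phi(X)}{X(X-1)}=c_3^3X-\frac{c_1^3}{X}-\frac{c_2^3}{X-1}+\Pi^2k\tag{4.1}$$
for a rational number $k=k(F)$. Adding $\Delta_c$ to $F$ changes $k$ by $\pm1$, so $k$ runs through a coset of $\mathbb Z$. We have $\operatorname{disc}\Phi=\Pi^6D_F$. The polynomial $\Phi$ has the root
$$\phi=-c_1w_1/c_3,\qquad\text{with}\quad\phi-1=c_2w_2/c_3.$$

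For $c=\pm(1,1,1)$ this is Shanks's family. Here $k\in\mathbb Z$, $D_F=(k^2+k+7)^2$, and $\sigma:\phi\mapsto1/(1-\phi)$ is an automorphism of $O_F$ preserving $\langle w_1,w_2\rangle$.

Call $c$, or a marking with vector $c$, *small* if $\Pi\le N^{1/100}$. Call a pair *principal* if it has a small marking and $W\ge N^{6/5}$.

**Lemma 6.** *Let $c\in\mathcal C$ be small and $F\in\mathcal F_c$.*

*(a) If $|k|<N^{1/2}$, then $|D_F|^{1/2}\ll N^{1.01}$.*

*(b) If $|k|\ge N^{1/2}$, then $(c,F)$ comes from a marked pair, and*
$$W=\Pi k^2\big(1+O(N^{-1/3})\big),\qquad R(U)=\log^2(\Pi|k|)-Q+O(N^{-1/3}).\tag{4.2}$$

*(c) A principal pair has exactly $12$ small markings, and they yield $12/|\mathrm{Aut}(K,U)|$ distinct data $(c,F)$. The group $\mathrm{Aut}(K,U)$ is nontrivial exactly when $c=\pm(1,1,1)$.*

*Proof.* (a) The coefficients of $\Phi$ are $O(\Pi^2N^{1/2})$, and its discriminant is quartic in them.

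(b) Put $J=\Pi^2k$. By (4.1) and the intermediate value theorem, $\Phi$ has three real roots $\phi_1,\phi_2,\phi_3$. Up to factors $1+O(\Pi/|k|)$, the numbers $\phi_1$, $\phi_2-1$ and $\phi_3$ are
$$c_1^3/J,\qquad c_2^3/J,\qquad-J/c_3^3 .$$
A primitive linear factor of $F$ would take the values $\pm1$ at the $e_i$, and would give $\Phi$ a root $\pm c_1/c_3$. This is incompatible with the estimates, so $F$ is irreducible. The estimates also give the formula for $W$.

Put $\ell_i=\log|J/c_i^3|$. For $n\in\mathbb Z^3$ with $\sum n_i=0$, the logarithmic embedding of $\prod w_i^{n_i}$ is
$$-(n_1\ell_1,n_2\ell_2,n_3\ell_3)+O\big(\Pi|k|^{-1}\max|n_i|\big)\quad\text{modulo }\mathbb R(1,1,1).\tag{4.3}$$
Hence $U=\langle w_1,w_2\rangle$ has rank two, and
$$R(U)=\tfrac13(\ell_1\ell_2+\ell_2\ell_3+\ell_3\ell_1)+O(N^{-1/3}).$$
The main term equals $\log^2(\Pi|k|)-Q$.

(c) By (a), every small marking of a principal pair has $|k|\ge N^{1/2}$. Then $|\ell_i-\log|k||\le0.04\log|k|$. By (4.3), $\log H(\prod w_i^{n_i})$ is within five percent of $(\max n_i-\min n_i)\log|k|$. The factor $\max n_i-\min n_i$ is $2$ for the six ratios $w_i/w_j$, and at least $3$ for all other nontrivial elements.

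So $U$ determines the set of these six ratios. Up to order and a common factor, any other small marking therefore uses the triple $(w_i)$ or the triple $(w_i^{-1})$. The second is impossible, since $1/\phi$, $1/(\phi-1)$ and $1$ are linearly independent over $\mathbb Q$. Six orderings and two signs of $c$ give $12$ markings.

The group $\mathrm{Aut}(K,U)$ acts freely on the markings, and its orbits are the fibres of the map to $(c,F)$. A nontrivial automorphism has order $3$. It permutes the triple cyclically, up to a common factor, while preserving $c$. This forces $c=\pm(1,1,1)$. The converse was noted above. ∎

## 5. Non-principal pairs are negligible

For a unit $u$, put $\ell(u)=(\log_N|u_i|)_{i=1}^3$. For $s,t\in\mathbb R^3$, put
$$\|s\|=\max s_i-\min s_i,\qquad\tau(s,t)=\max_{i\ne j}(s_i+t_j).$$
Thus $H(u)=N^{\|\ell(u)\|}$.

**Lemma 7.** *Let $\rho=R(U)/x$. There is a basis $u,v$ of $U$ and an ordering of the embeddings with the following properties. Write $s=\ell(u)$, $t=\ell(v)$, $\alpha=s_1-s_2$, $\beta=s_2-s_3$ and $\lambda=\alpha+\beta$. Then $\alpha\ge\beta\ge0$, and*
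$$\lambda\le\|t\|\le\frac{3\rho+\alpha\beta}{\lambda},\tag{5.1}$$
$$\sum_{\pm,\pm}\tau(\pm s,\pm t)\le\frac{17\lambda}{8}+\frac{6\rho}{\lambda}.\tag{5.2}$$

*Proof.* Choose $u\neq1$ with $\|\ell(u)\|$ minimal. Reordering the embeddings, and inverting $u$ if necessary, gives $\alpha\ge\beta\ge0$. Extend $u$ to a basis $u,v$, and put
$$y=t_2-t_1,\qquad z=t_2-t_3,\qquad\eta=y-z.$$
The determinant with rows $(1,1,1),s,t$ equals $\alpha z+\beta y$. After inverting $v$ if necessary, it equals $3\rho$. Therefore
$$y=\frac{3\rho+\alpha\eta}{\lambda},\qquad z=\frac{3\rho-\beta\eta}{\lambda}.$$

Replacing $v$ by $uv$ decreases $\eta$ by $\lambda$, so we may assume $-\alpha<\eta\le\beta$. If $yz<0$, then $\|t\|=|\eta|<\lambda$, contradicting minimality. Hence $y,z\ge0$ and $\|t\|=\max(y,z)$. This gives (5.1).

Since $s_1\ge s_2\ge s_3$, $t_2\ge\max(t_1,t_3)$ and $\eta\le\alpha$, we have
$$\tau(s,t)\le s_1+t_2,\qquad\tau(-s,t)\le t_2-s_3,\qquad\tau(s,-t)\le s_1-t_3,$$
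$$\tau(-s,-t)\le-s_3-t_1+\max(0,-\beta-\eta).$$
The sum of the four bounds is
$$2\lambda+\frac{6\rho}{\lambda}+\frac{(\alpha-\beta)\eta}{\lambda}+\max(0,-\beta-\eta).$$
The last two terms together are convex in $\eta$. At both endpoints of $[-\alpha,\beta]$ they add up to $\beta(\lambda-2\beta)/\lambda\le\lambda/8$. ∎

Since $\alpha\beta\le\lambda^2/4$, inequality (5.1) gives $\lambda\le2\sqrt\rho$. With (2.1) we recover a form of Cusick's inequality:
$$W(U)\le8e^{2\sqrt{R(U)}}.\tag{5.3}$$

**Proposition 8.** *The sum of $W(U)$ over the isomorphism classes of non-principal pairs with $R(U)\le x$ is $O(N^{3-1/1000})$.*

*Proof.* For each pair choose $u,v$ as in Lemma 7. Then $\lambda\le2$ and $W\le8N^\lambda$. The index of $U$ in $O_K^1$ is $O(x)$, so each field carries $O(N^\varepsilon)$ of our pairs. In particular, the minimal polynomial of $u$ determines the pair up to $O(N^\varepsilon)$ choices.

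We fix the type $(A,B)$ of $u$ and put $T=AB\asymp N^\lambda$. We also restrict $W$ and $I=[O_U:\mathbb Z[u]]$ to dyadic ranges.

**Case 1: $W\le N^{1.43}$.** Pairs with $\lambda\le1$ contribute $O(N^{2+\varepsilon})$, so assume $\lambda>1$. By (2.1), $IW\ll T$.

If $IW\ge N^{-0.1}T$, Lemma 3 bounds the contribution by
$$N^\varepsilon W\big(T/I+\sqrt{TI}\big)\ll N^\varepsilon\big(N^{0.1}W^2+T\sqrt W\big)\ll N^{2.96+\varepsilon}.$$

Suppose instead that $IW<N^{-0.1}T$. Since $|u_1/u_2|=N^\alpha\ge N^{1/2}$, formula (2.1) forces $|1-u_3/u_2|\ll N^{-0.1}$. Thus $\beta=o(1)$, and (5.1) gives $\lambda^2\le3+o(1)$. Hence $T\ll N^{1.735}$.

Moreover $|u_1|\asymp T^{2/3}$ and $|u_2|\asymp|u_3|\asymp T^{-1/3}$. It follows that
$$b\ll T^{1/3},\qquad b^2-4a=u_1^2(u_2-u_3)^2+O(1)\ll1+N^{-0.2}T^{2/3}.$$
There are $O(N^{1.535})$ such $(a,b)$. They contribute $O(N^{2.965+\varepsilon})$.

**The remaining cases.** From now on $W>N^{1.43}$, so $1.42\le\lambda\le2$. The elements $1,u,v,uv$ span $K$ over $\mathbb Q$. Otherwise $\mathbb Q+\mathbb Qu$ would be a vector space over $\mathbb Q(v)=K$.

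Express these four elements in a basis of $O_U$. The four $3\times3$ minors are the coefficients of a nontrivial integral relation among them. Up to a common unit factor, the four subtriples are $\{1,u^{\pm1},v^{\pm1}\}$. So the minors are bounded by the four numbers $6N^{\tau(\pm s,\pm t)}/W$. At most one minor vanishes, since no two of the four elements have a rational ratio.

**Case 2: no minor vanishes.** On $[1.42,2]$ we have $17\lambda/8+6/\lambda\le7.25$. By (5.2) the relation has the form
$$v(m_3u+m_4)=m_1u+m_2,\qquad0<|m_1m_2m_3m_4|\ll N^{7.25}/W^4 .$$
There are $O(N^{7.25+\varepsilon}/W^4)$ such integer quadruples. Fix one, and put $d=m_1m_4-m_2m_3$. Then $d\neq0$ because $v$ is irrational, and
$$(m_1-m_3v)(m_3u+m_4)=d .$$
The elements $m_1u+m_2$ and $m_3u+m_4$ therefore have the same norm $q$, and $q\mid d^3$. For each of the $O(N^\varepsilon)$ values of $q$ we get two linear equations in $a,b$:
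$$m_1^3+m_1^2m_2b+m_1m_2^2a+m_2^3=q=m_3^3+m_3^2m_4b+m_3m_4^2a+m_4^3 .$$
Their determinant is $\pm m_1m_2m_3m_4d\ne0$, so they determine $(a,b)$. The contribution is
$$\ll N^{7.25+\varepsilon}/W^3\ll N^{2.96+\varepsilon}.$$

If one minor vanishes, we invert $u$ or $v$ as needed to obtain a marking
$$c_1u+c_2v+c_3=0 .$$
This does not change $H(u)$ or $H(v)$, and at most interchanges $A$ and $B$.

**Case 3: $c_1+c_2\ne0$.** By (5.1), $H(v)\le T':=N^{3/\lambda+\lambda/4}$. Lemma 5 and (2.1) give
$$|c_1|\ll C_1:=(T'/W)^{1/3},\qquad|c_2|\ll C_2:=(T/W)^{1/3}.$$
Given $c_1$ and $c_2$, there are $O(N^\varepsilon)$ choices of $c_3$, because $c_3$ divides $c_1^3+c_2^3\neq0$.

We have $\Delta_c(Xe_1+Ye_3)=\pm c_2^2XY(c_3X-c_1Y)$. So for fixed $c$, Lemma 4 places $(a,b)$ in a progression with difference $c_2^2(c_1,-c_3)$. This leaves
$$\ll1+c_2^{-2}\min(A/|c_1|,B)\le1+c_2^{-2}\sqrt{T/|c_1|}$$
possibilities. The contribution is
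$$\ll N^\varepsilon W\big(C_1C_2+\sqrt{TC_1}\big)=N^\varepsilon\Big((WTT')^{1/3}+W^{5/6}T^{1/2}T'^{1/6}\Big).$$
The first term in brackets is $O(N^{2.2})$. The second is $O(W^{5/6}N^{4/3})$, because $13\lambda/24+1/(2\lambda)\le4/3$ on $[1,2]$.

Put $\kappa=1/400$. If $W\le N^{2-\kappa}$, the contribution is $O(N^{3-1/480+\varepsilon})$. If $W>N^{2-\kappa}$, then $\lambda\ge2-\kappa-o(1)$, so $T'\le N^{2+\kappa}$. Then
$$c_1\ll N^{2\kappa/3},\qquad c_2\ll N^{\kappa/3},\qquad c_3\ll N^{2\kappa}.$$
Hence $\Pi\ll N^{3\kappa}$, and the pair is principal.

**Case 4: $c_1+c_2=0$.** Now $v-u$ is a nonzero integer, and $u,v$ both have norm one. So $f+1$ has two integer roots, and therefore three, say $n_1,n_2,n_3$. The units $u-n_i$ generate $U$ and have product $1$. Since $U$ has rank two, the $n_i$ are distinct. Translating the middle one to $0$ gives
$$U=\langle\theta,\theta-m\rangle,\qquad\theta(\theta-m)(\theta-n)=1,\qquad mn<0,\quad|m|\le|n|.$$
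If $|m|\le N^{1/100}$, the relation among $\theta$, $\theta-m$ and $1$ is a small marking, and the pair is principal.

Otherwise write $|m|=N^\mu$ and $|n|=N^\nu$, with $1/100<\mu\le\nu$. The conjugates of $\theta$ lie within $o(1)$ of $0,m,n$, so $W\asymp N^{\mu+2\nu}$. Up to $O(1/\log N)$,
$$\ell(\theta)=(-\mu-\nu,\ \mu,\ \nu),\qquad\ell(\theta-m)=(\mu,\ -\mu-\nu,\ \nu).$$
So $R(U)\le x$ implies $\nu^2+2\mu\nu\le1+o(1)$.

A dyadic range of $(m,n)$ contributes $O(N^{2\mu+3\nu})$. If $\nu\le1/2$, this is $O(N^{5/2})$. If $\nu>1/2$, then
$$(2\mu+3\nu)^2=9(\nu^2+2\mu\nu)-\mu(6\nu-4\mu)\le9-\tfrac1{100}+o(1).$$
So this case contributes $O(N^{3-1/600+\varepsilon})$. ∎

## 6. Averaging over a family

Fix $c\in\mathcal C$. We use the following systems of weights $\chi_p$ on the overorders of $O_{F,p}=O_F\otimes\mathbb Z_p$.

1. $\chi_p=1$ for $\mathbf h=h$, or $\chi_p=\chi_p^*$ for $\mathbf h=h^*$.
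2. For $c=\pm(1,1,1)$, either of these multiplied by the indicator of stability under $\sigma$.
3. For fixed $z$, the indicator of maximality if $p\le z$, and $1$ if $p>z$. Here implied constants may depend on $z$.

Define
$$Z_p(s,F)=\sum_{O\supseteq O_{F,p}}\frac{\chi_p(O)L_p(s,O)}{[O:O_{F,p}]^s},\qquad Z(s,F)=\prod_pZ_p(s,F).$$
The definition of $Z_p$ makes sense for $F=F_0+j\Delta_c$ with $j\in\mathbb Z_p$ and $D_F\neq0$. For $r\in\{1,2\}$ put
$$\mathfrak S_r(c)=\prod_p\int_{\mathbb Z_p}Z_p(1,F_0+j\Delta_c)^r\,dj,\tag{6.1}$$
where $\mathbb Z_p$ has measure one. The constant $\mathfrak S(c)$ of Theorem 1 is $\mathfrak S_1(c)$ for the first system of weights.

**Proposition 9.** *The product (6.1) converges absolutely, and $0<\mathfrak S_r(c)\ll\Pi^\varepsilon$. There is an absolute $\delta>0$ such that, for small $c$ and any interval $\mathcal I\subseteq\{N^{1/2}\le|k|\le2N\}$,*
$$\sum_{F\in\mathcal F_c,\ k(F)\in\mathcal I}Z(1,F)^r=\mathfrak S_r(c)|\mathcal I|+O\big(|\mathcal I|N^{-\delta}+N^{1/2}\big).$$

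We use the following case of the zero density theorem of Kowalski and Michel [KM, Theorem 2].

> There is an absolute constant $B_0$ such that, for $X,T\ge2$ and $3/4\le\sigma_0<1$, the functions $\zeta_K/\zeta$ of the totally real cubic fields with $D_K\le X$ have in total $O(T^{B_0}X^{B_0(1-\sigma_0)})$ zeros with $\operatorname{Re}s\ge\sigma_0$ and $|\operatorname{Im}s|\le T$.

Their theorem is applied to two families: the cubic Dirichlet characters, and the dihedral cusp forms attached to the non-cyclic fields. Each family has polynomial size, has a fixed gamma factor, and satisfies the Ramanujan bound.

*Proof.* **Local coefficients.** Write $Z_p(s,F)^r=\sum_{e\ge0}a_{p,e}(F)p^{-es}$. By Lemma 2,
$$a_{p,e}(F)\ll(e+1)^3p^{2e/3},\qquad\text{and}\qquad a_{p,e}(F)\ll(e+1)^3\quad\text{if }p\nmid D_F .\tag{6.2}$$

We claim that $a_{p,e}(F)$ depends only on $F$ modulo $p^{2e+2}$. Identify $O_{F,p}$ with $\mathbb Z_p^3$ by the basis $1,\theta,\theta^2$. An overlattice $\Lambda$ of index at most $p^e$ lies in $p^{-e}\mathbb Z_p^3$. Changing $F$ by a multiple of $p^{2e+2}$ therefore changes products of elements of $\Lambda$ by elements of $p^2\Lambda$.

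Such a change affects neither whether $\Lambda$ is a ring nor the ring $\Lambda/p^2\Lambda$. That ring determines $L_p$ and $\chi_p^*$, and it determines maximality by the Davenport–Heilbronn criterion [BST, §3]. For the second system of weights, note also that the matrix of $\sigma$ has entries in $\mathbb Z[k]$. This proves the claim.

Let $\bar a_{p,e}$ be the mean of $a_{p,e}(F_0+j\Delta_c)$ over $j\in\mathbb Z_p$. Suppose $p\nmid\Pi$, and $p>z$ in the case of the third system. The discriminant is a quartic in $j$ with leading coefficient $\Pi^2$. So $p\mid D_F$ with probability at most $4/p$.

If $p\nmid D_F$, then $a_{p,1}(F)=r(n_F-1)$, where $n_F$ is the number of zeros of $F$ in $\mathbb P^1(\mathbb F_p)$. The three points $e_i$ are never zeros. Each of the other $p-2$ points is a zero for exactly one $j\bmod p$. So the mean of $n_F$ is $1-2/p$. With (6.2) this gives
$$\bar a_{p,0}=1,\qquad\bar a_{p,1}\ll p^{-1/3},\qquad\bar a_{p,e}\ll e^3(1+p^{2e/3-1})\quad(e\ge2).$$

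Write $Z(s,F)^r=\sum a_n(F)n^{-s}$. Then $a_n(F)\ll n$, and $a_n(F)$ is periodic in $k$ with period $O(n^4)$. Let $\bar a_n$ be its mean. The Chinese remainder theorem factors $\bar a_n$ into local means. Using (6.2) at the excluded primes, we get
$$\sum_n|\bar a_n|n^{-3/4}\ll\Pi^\varepsilon,\qquad\sum_n\frac{\bar a_n}{n}=\mathfrak S_r(c).\tag{6.3}$$
Every factor in (6.1) is positive, so the first assertion follows.

**Truncation.** For $k\in\mathcal I$, the field $K$ of $F$ has $D_K\le N^5$. By the zero density theorem there is an absolute $\eta\in(0,1/8)$ such that, apart from $O(N^{1/4})$ exceptional fields, $L(s,O_K)$ has no zero with
$$\operatorname{Re}s\ge1-2\eta,\qquad|\operatorname{Im}s|\le\log^3N .$$
For the non-exceptional fields, the Borel–Carathéodory and three circles theorems give, in the usual way,
$$L(s,O_K)\ll N^\varepsilon\qquad(\operatorname{Re}s\ge1-\eta,\ |\operatorname{Im}s|\le\log^2N).$$

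The quotient $Z(s,F)/L(s,O_K)$ is a product over $p\mid D_F$ of factors that are holomorphic and $O(1)$ on $\operatorname{Re}s\ge3/4$. So $Z(s,F)$ satisfies the same bound.

Put $Y=N^{1/20}$. In the integral $\frac1{2\pi i}\int_{(1)}Z(1+s,F)^r\,\Gamma(s)Y^s\,ds$, move the part with $|\operatorname{Im}s|\le\log^2N$ to $\operatorname{Re}s=-\eta$. This gives
$$Z(1,F)^r=\sum_n\frac{a_n(F)}{n}e^{-n/Y}+O(N^\varepsilon Y^{-\eta}).\tag{6.4}$$

For fixed $c$, the form $F$ is determined by the unit $w_1\in K$, and $\log H(w_1)\ll\log N$. So only $O(N^{1/4+\varepsilon})$ forms have an exceptional field. For those forms, (6.4) holds trivially with error $O(Y)$.

Finally, periodicity gives $\sum_{k\in\mathcal I}a_n(F)=\bar a_n|\mathcal I|+O(n^5)$. Summing (6.4) and using (6.3), we obtain the main term $\mathfrak S_r(c)|\mathcal I|$ with error
$$\ll N^\varepsilon\big(|\mathcal I|Y^{-\eta}+Y^5+N^{1/4}Y\big).$$
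This proves the proposition. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

Let $S(x)$ be the sum in (1.1). Grouping orders by their unit groups gives
$$S(x)=\sum_{(K,U):\,R(U)\le x}\frac1{|\mathrm{Aut}(K,U)|}\sum_{O\subset K,\ O^1=U}\mathbf h(O).$$
By (2.3) and (5.3), the inner sum is $O(N^\varepsilon W)$. By Proposition 8, the non-principal pairs contribute $O(N^{3-\delta})$. Here and below, $\delta>0$ may decrease from line to line.

Let $c$ be small, and put
$$t_c=\sqrt{x+Q},\qquad k_c=e^{t_c}/\Pi .$$
Since $0\le Q\le\log^2\Pi$, we have
$$0\le t_c-\sqrt x\le\frac{\log^2\Pi}{2\sqrt x}\le\frac{\log\Pi}{200},\qquad N^{0.99}\le k_c\le N\Pi^{-199/200}.\tag{7.1}$$
By (4.2), the condition $R(U)\le x$ agrees with $|k|\le k_c$, except for $O(k_cN^{-1/3})$ values of $k$ near $\pm k_c$. In particular there are $O(N^{1.02})$ principal pairs with $R(U)\le x$.

Consider a principal pair with data $(c,F)$. By (2.2) and Lemma 1, its inner sum is $WZ(1,F)/4R(U)$, minus the terms coming from overorders $O\supseteq O_U$ with $O^1\ne U$.

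Such an overorder has $R(O)\le x/2$. So $\sqrt{D_O}\le8N^{\sqrt2}$ by (5.3), and its index $m$ satisfies $m\gg WN^{-\sqrt2}$ and $m^2\mid W^2$. By Lemma 2 there are $O(m^{2/3+\varepsilon})$ overorders of index $m$. The omitted terms therefore total
$$\ll N^\varepsilon W^{2/3}N^{\sqrt2/3}\ll N^{1.81}.$$
Summed over all principal pairs, this is $O(N^{2.83})$.

We may also add the data with $|k|\ge N^{1/2}$ and $W<N^{6/5}$, at a cost of $O(N^{2.3})$. Lemma 6 now gives
$$S(x)=\frac1{48}\sum_{c\text{ small}}\ \sum_{\substack{F\in\mathcal F_c\\N^{1/2}\le|k|\le k_c}}\frac{\Pi k^2\,Z(1,F)}{\log^2(\Pi|k|)-Q}+O(N^{3-\delta}).\tag{7.2}$$
To absorb the errors from (4.2), we used $Z(1,F)\ll N^\varepsilon$ and the bound
$$\sum_{c\text{ small}}\Pi k_c^3\le N^3\sum_c\Pi^{-1.98}\ll N^3 .$$

Apply Proposition 9 and partial summation to each sign of $k$, and substitute $t=\log(\Pi|k|)$. The inner sum in (7.2) becomes
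$$\frac{2\,\mathfrak S(c)}{\Pi^2}\int_{\sqrt x/2}^{t_c}\frac{e^{3t}\,dt}{t^2-Q}+O(\Pi k_c^3N^{-\delta}).$$
This proves (1.2).

Uniformly for small $c$, the integral is $\frac{e^{3t_c}}{3x}(1+O(x^{-1/2}))$. By (7.1),
$$e^{3t_c}=N^3\big(1+O(\Pi^{1/10}x^{-1/2})\big).$$
Summing over $c$ and completing the sum gives (1.1).

To remove the weights, we must add twice the part of $S(x)$ coming from orders with $|\mathrm{Aut}\,O|=3$. By Lemma 6(c), the principal pairs contribute to this part exactly through the $\sigma$-stable orders in the families $c=\pm(1,1,1)$. The same calculation with the second system of weights gives (1.1) with constant $C+\mathfrak S^\sigma/18$. Here $\mathfrak S^\sigma$ is $\mathfrak S_1(1,1,1)$ for that system. ∎

### Proof of Theorem 2

We use the standard correspondence between periodic tori and lattice classes; see [ELMV] and [DGL, §2]. A periodic torus corresponds to a cubic field $K\subset\mathbb R^3$ spanning $\mathbb R^3$, together with a $K^\times$-class of lattices in $K$. If $O$ is the multiplier ring, the period lattice is $\log|O^\times|$ and the volume is $R(O)$.

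An isomorphism class of orders has $6/|\mathrm{Aut}\,O|$ images in $\mathbb R^3$. So the number of tori of volume at most $x$ is $6S(x)$ with $\mathbf h=h^*$. The families $c=\pm(1,1,1)$ give a positive proportion of this count, and their fields are cyclic.

Fix $Y\ge1$. By the preceding proof, the tori attached to principal pairs with $\Pi\le Y$ make up a proportion $1-O(Y^{-1/2})-o(1)$ of the total. For these pairs, $|k|\ge N^{1/2}$ and $\ell_i=\log|k|+O(\log Y)$. By (4.3), their period lattices divided by $\log|k|$ converge uniformly to $\{n\in\mathbb Z^3:\sum n_i=0\}$. Now let $Y\to\infty$. ∎

### Proof of Theorem 3

The upper bound follows from Theorem 1.

The derivation of (7.2) also applies to $\sum_{R_K\le x}h_K$. The terms with $c=\pm(1,1,1)$ are multiplied by $3$, and $Z(1,F)$ is replaced by
$$Z^{\max}(F)=\frac{L(1,O_K)}{[O_K:O_F]}.$$
Let $Z^{(z)}$ be formed with the third system of weights, and $Z$ with the weights $1$. Then
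$$0<Z^{\max}(F)\le Z^{(z)}(1,F)\le Z(1,F).$$
The terms with $\Pi>Y$ therefore contribute $O((Y^{-1/2}+o(1))N^3/x)$. It suffices to show that each fixed $c$ contributes asymptotically a positive multiple of $N^3/x$.

Fix $c$. Write $F_j=F_0+j\Delta_c$ and $D(j)=D_{F_j}$. We claim that, for large $p$:

> If $O_{F_j}$ is not maximal at $p$, then $p^2\mid E(j)$ for some irreducible factor $E$ of $D$.

Indeed $p^2\mid D(j)$, and a large prime divides the value of at most one irreducible factor $E$. If $E$ is a simple factor, we are done.

Suppose that $E$ is a multiple factor and $p\,\|\,E(j)$. Hensel's lemma gives a root $j_0\in\mathbb Z_p$ of $E$ with $p\,\|\,j-j_0$. The forms $F_{j_0}$ and $\Delta_c$ have no common zero, even modulo $p$, because $F_{j_0}(e_i)=1$.

If $F_{j_0}$ were $X^2Y$ in suitable coordinates, then $D'(j_0)$ would be a nonzero multiple of $\Delta_c(0,1)\ne0$. Since $D'(j_0)=0$, the form $F_{j_0}$ has a triple root. Then $F_j=F_{j_0}+(j-j_0)\Delta_c$ is Eisenstein at $p$ in suitable coordinates, so its ring is maximal at $p$. This proves the claim.

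Next, (SF) in degree $\deg E$ implies that the set of $j$ with $p^2\mid E(j)$ for some $p>z$ has upper density tending to $0$ as $z\to\infty$. To see this, cover all but an arbitrarily small proportion of the integers by finitely many disjoint progressions. Choose their moduli to be high powers of $\prod_{p\le z}p$, so that the part of $E(j)$ composed of primes $p\le z$ is constant on each. Divide by that constant and apply (SF) to each progression.

Now $Z^{\max}(F)=Z^{(z)}(1,F)$ unless $O_F$ is non-maximal at some $p>z$. By Cauchy–Schwarz and Proposition 9 with $r=2$, replacing $Z^{\max}$ by $Z^{(z)}$ changes the contribution of $c$ by at most $(\epsilon_z+o(1))N^3/x$, where $\epsilon_z\to0$ as $z\to\infty$. Proposition 9 with $r=1$ gives the asymptotics of the sum with $Z^{(z)}$.

The resulting constants have a positive limit as $z\to\infty$. Indeed, by the claim, imposing maximality at $p$ changes the local factor in (6.1) by $O_c(p^{-2})$, and that factor remains positive. This proves the asymptotic formula under (SF).

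For $c=\pm(1,1,1)$ we have $D=(k^2+k+7)^2$, so only the elementary quadratic case of (SF) is needed. This gives the lower bound unconditionally. ∎

## References

[BST] M. Bhargava, A. Shankar, J. Tsimerman, *On the Davenport–Heilbronn theorems and second order terms*, Invent. Math. 193 (2013).

[CR] E. Corso, F. Rodriguez Hertz, *Unboundedness of shapes of unit lattices in totally real cubic fields*, arXiv:2502.16338.

[Cu] T. W. Cusick, *Lower bounds for regulators*, Lecture Notes in Math. 1068 (1984), 63–73.

[De1] A. Deitmar, *Class numbers of orders in cubic fields*, J. Number Theory 95 (2002); arXiv:math/0005242.

[De2] A. Deitmar, *A prime geodesic theorem for higher rank spaces*, Geom. Funct. Anal. 14 (2004).

[DF] B. N. Delone, D. K. Faddeev, *The Theory of Irrationalities of the Third Degree*, Amer. Math. Soc., 1964.

[DGL] N.-T. Dang, N. Gargava, J. Li, *Density of shapes of periodic tori in the cubic case*, arXiv:2502.12754.

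[DGS] A. Deitmar, Y. Gon, P. Spilioti, *A prime geodesic theorem for $\mathrm{SL}_3(\mathbb Z)$*, arXiv:1711.05361.

[DH] A. Deitmar, W. Hoffmann, *Asymptotics of class numbers*, Invent. Math. 160 (2005); arXiv:math/0310372.

[DL] N.-T. Dang, J. Li, *Equidistribution and counting of periodic flat tori*, arXiv:2202.08323; see also Comment. Math. Helv. 101 (2026), 47–113.

[DP] A. Deitmar, M. Pavey, *Class numbers of orders in quartic fields*, arXiv:math/0605111.

[DS] O. David, U. Shapira, *Dirichlet shapes of unit lattices and escape of mass*, Int. Math. Res. Not. (2018).

[ELMV] M. Einsiedler, E. Lindenstrauss, P. Michel, A. Venkatesh, *Distribution of periodic torus orbits and Duke's theorem for cubic fields*, Ann. of Math. 173 (2011).

[En] V. Ennola, *Cubic number fields with exceptional units*, in Computational Number Theory, de Gruyter, 1991, 103–128.

[Gr] G. Greaves, *Power-free values of binary forms*, Quart. J. Math. 43 (1992).

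[Ho] C. Hooley, *On the power free values of polynomials*, Mathematika 14 (1967).

[KM] E. Kowalski, P. Michel, *Zeros of families of automorphic $L$-functions close to 1*, Pacific J. Math. 207 (2002).

[Ne] J. Neukirch, *Algebraic Number Theory*, Springer, 1999.

[OAI] OpenAI, *Squarefree values of quartics and power-free values of polynomials*, preprint, September 2026, github.com/openai/math.

[Oh] H. Oh, *Finiteness of compact maximal flats of bounded volume*, Ergodic Theory Dynam. Systems 24 (2004).

[Sa] P. Sarnak, *Class numbers of indefinite binary quadratic forms*, J. Number Theory 15 (1982), 229–247.

[Sh] D. Shanks, *The simplest cubic fields*, Math. Comp. 28 (1974).

[Th] E. Thomas, *Fundamental units for orders in certain cubic number fields*, J. Reine Angew. Math. 310 (1979).
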